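# Lipschitz-free spaces over Banach spaces: a c₀ dichotomy, weak sequential completeness, and the space 𝓕(L₁)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Banach spaces X whose Lipschitz-free space 𝓕(X) contains c₀, and show that 𝓕(X) then contains every separable Banach space. This never happens when X has the Radon–Nikodým property. We prove that 𝓕(L₁) is isomorphic to Pełczyński's universal space, whereas 𝓕(ℓ₁) is weakly sequentially complete and has the Dunford–Pettis property. Free spaces over all reflexive spaces are weakly sequentially complete. Finally, the free spaces over c₀, L₁ and ℓ_p (1 ≤ p < ∞) are pairwise non-isomorphic.

## 1. Introduction

Hille, Szarek, Worm and Ziemlańska [10] proved a Schur-like property for signed measures on a complete separable metric space M. If a sequence is bounded in total variation and converges against every bounded Lipschitz function, then it converges in the dual bounded Lipschitz norm. They deduced weak sequential completeness theorems, and showed that the bound on the variation cannot be dropped.

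What survives without that bound is a question about the completion of the space of measures. For bounded M this completion is isomorphic to 𝓕(M) ⊕ ℝ. Here the *Lipschitz-free space* 𝓕(M) is the closed span of the point evaluations in Lip₀(M)\*. Norm convergence survives exactly when M is purely 1-unrectifiable [1]. For other spaces one asks whether 𝓕(M) is at least weakly sequentially complete (WSC), or whether it contains c₀, the basic obstruction.

### Previous results

- Cúth, Doucha and Wojtaszczyk [6] proved that 𝓕(ℝⁿ) is WSC, using a theorem of Bourgain [4].
- Kochanek and Pernecká [13], together with the compact reduction of Aliaga, Noûs, Petitjean and Procházka [2], showed that 𝓕(X) is WSC for superreflexive X. For the stronger property (V\*) see [3, 11].
- Whether 𝓕(ℓ₁) is WSC, or even omits c₀, is recorded as open in [11].
- Mason [15] proved that 𝓕(ℝⁿ) has the Dunford–Pettis property.
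- For 1 < p < ∞, 𝓕(ℓ_p) is not isomorphic to 𝓕(c₀) [2]. Cúth and Kalenda [7] showed that 𝓕(ℓ₂) determines ℓ₂ up to isomorphism among infinite-dimensional spaces.

### New results

All spaces are real. Pełczyński's space 𝕌 has a basis and contains a complemented copy of every separable space with the bounded approximation property [14, I, 1.e.13 and 2.d.10].

**Theorem A.** 𝓕(L₁) is isomorphic to 𝕌.

**Theorem B.** For a Banach space X the following are equivalent.

1. 𝓕(X) contains a copy of c₀.
2. 𝓕(X) contains a complemented copy of C[0,1], and hence a copy of every separable Banach space.
3. There are standard probability spaces (A,m) and (Θ,P), a bounded operator S: L₁(m⊗P) → X and a weak\* null sequence (rₙ) in L_∞(P) such that the X-valued measures νₙ(B) = S(1_B ⊗ rₙ) on A do not tend to 0 in variation norm.

These conditions fail if X has the Radon–Nikodým property. They hold if some operator L₁ → X is not completely continuous. For a dual space X = Y\*, they hold if and only if Y contains ℓ₁.

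For example, the free space over James's space omits c₀. It is not WSC, since it contains James's space. This separates two of the properties whose equivalence for free spaces is asked about in [3].

A space has *property (u)* if every weakly Cauchy sequence differs by a weakly null sequence from the partial sums of a weakly unconditionally Cauchy (wuC) series.

**Theorem C.** 𝓕(X) is WSC if X is reflexive, or if X = Y\* is separable and Y has property (u). In particular, for X with an unconditional basis, 𝓕(X) is WSC if and only if X does not contain c₀. The space 𝓕(ℓ₁) is WSC and has the Dunford–Pettis property.

**Theorem D.** The spaces 𝓕(c₀), 𝓕(L₁) and 𝓕(ℓ_p), 1 ≤ p < ∞, are pairwise non-isomorphic.

There are two main tools. Proposition 3 turns martingales in X into complemented subspaces of 𝓕(X). It uses directional derivatives of measures, as in the lifting theorem of Godefroy and Kalton [8], and fast oscillations of the kind used in convex integration. Lemma 4 controls a weakly Cauchy sequence by a single scalar measure. Its cut-off argument descends from Bourgain [4], and our use of property (u) parallels [5].

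## 2. Preliminaries

For a Lipschitz map f with values in a Banach space, ⟨μ,f⟩ denotes the value at μ of the linearization of f − f(0). If fₙ → f pointwise with bounded Lipschitz constants, then ⟨μ,fₙ⟩ → ⟨μ,f⟩. We regard compactly supported signed measures of total mass zero as elements of 𝓕(X).

We use two results on free spaces.

**(GK)** [8] A separable X is isomorphic to a complemented subspace of 𝓕(X). If X has the bounded approximation property, so does 𝓕(X).

**(CR)** [2, Section 2] 𝓕(X) is WSC if 𝓕(K) is WSC for every compact K ⊂ X. If 𝓕(X) contains c₀, so does some 𝓕(K). For every weakly null sequence in 𝓕(X) and every ε > 0, some 𝓕(K) contains a weakly null sequence that is termwise within ε of it.

We always enlarge K to be compact and absolutely convex, and write ‖·‖_K for the supremum norm on K.

Let 𝒞 be the algebra of functions Φ(x₁\*,…,x_k\*) with Φ ∈ C^∞(ℝᵏ) and x_j\* ∈ X\*. It is dense in C(K). We write 𝒞_Y when the functionals come from a 1-norming subspace Y ⊂ X\*.

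**Lemma 1.**

(a) Every 1-Lipschitz f: K → ℝ is a uniform limit on K of functions g ∈ 𝒞_Y with ‖Dg‖_K ≤ 1.

(b) If μ ∈ 𝓕(K) and ‖μ‖ < 1, there is a positive measure V on K × S_X, with separable support and mass at most 1, such that
$$\langle\mu,f\rangle=\int Df(x)v\;dV(x,v)\qquad(f\in\mathcal C).$$
We call V a *flow* for μ.

*Proof.* (a) Take a fine finite net (x_j) in K and a finite symmetric set (y_l) ⊂ B_Y that almost norms K − K. Then min_j (f(x_j) + max_l y_l(x − x_j)) approximates f on K. It has the form Φ((y_l(x))_l), with Φ 1-Lipschitz for the maximum norm. Mollify Φ.

(b) Write μ = Σ a_j(δ_{y_j} − δ_{x_j}) with a_j ≥ 0 and Σ a_j‖y_j − x_j‖ < 1. On each segment [x_j,y_j] put a_j times length measure, paired with the unit direction of the segment. ∎

## 3. Complemented subspaces from martingales

A *bump* is a measure ρ = φ dx on a finite-dimensional subspace G ⊂ X, where 0 ≤ φ ∈ C_c^∞(G). Its mass is |ρ|. For v ∈ G put
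$$[\rho,v]=-(\partial_v\varphi)\,dx\in\mathcal F(X).$$
This is linear in v, and ⟨[ρ,v],f⟩ = ∫ ∂_v f dρ. Hence ‖[ρ,v]‖ ≤ |ρ|‖v‖.

A bump can be *thickened* to any larger finite-dimensional subspace G ⊕ G′, by convolving it with a smooth probability density on G′ supported near 0. This preserves the mass. It moves the support, and each [ρ,v] with v ∈ G, as little as we wish.

**Lemma 2.** Let ρ be a bump on G and R: G → H a linear surjection, with H ≠ {0}. Let ψ ≥ 0 be smooth on H, periodic under a lattice, with mean λ. Put ρᵏ = ψ(kR·)ρ. As k → ∞,
$$|\rho^k|\to\lambda|\rho|,\qquad \big\|[\rho^k,w]-\lambda[\rho,w]\big\|\to0\quad(w\in\ker R).$$

*Proof.* By the Riemann–Lebesgue lemma, ψ(kR·) → λ weak\* in L_∞(G). If Rw = 0, then [ρᵏ,w] = −ψ(kR·)∂_wφ dx. These measures have bounded variation and a common compact support, and they converge weakly as measures to λ[ρ,w]. By Arzelà–Ascoli they converge in 𝓕(X). This last step is the compact case of the Schur-like property. ∎

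A *frame* for a Banach space E consists of:

- finite-dimensional subspaces {0} = E₀ ⊂ E₁ ⊂ ⋯ with dense union;
- linear projections πₙ of Eₙ₊₁ onto Eₙ;
- finite symmetric sets Σₙ ⊂ Eₙ with B_{Eₙ} ⊂ conv Σₙ and πₙΣₙ₊₁ ⊂ Σₙ.

**Proposition 3.** Let X be infinite-dimensional, let E have a frame, and let L ≥ 1. Suppose that for every ε > 0 there are:

- numbers εₙ > 0 with Σ_{n≥0} εₙ ≤ ε;
- a probability space with a filtration (𝒜ₙ), each 𝒜ₙ generated by a countable partition;
- 𝒜ₙ-measurable random vectors v_σⁿ ∈ X (σ ∈ Σₙ) and random operators Qₙ: X → Eₙ,

such that the following hold.

**(M1)** ‖v_σⁿ‖ ≤ L, ‖Qₙ‖ ≤ L and ‖Qₙv_σⁿ − σ‖ ≤ ε.

**(M2)** 𝔼[v_σⁿ⁺¹ | 𝒜ₙ] = vⁿ_{πₙσ} for σ ∈ Σₙ₊₁.

**(M3)** On each atom of 𝒜ₙ₊₁ there is a linear map J: Eₙ₊₁ → X, vanishing on Eₙ, with
$$v^{n+1}_\sigma\in J\sigma+\ker(Q_{n+1}-Q_n)+\varepsilon_nB_X\qquad(\sigma\in\Sigma_{n+1}).$$

Then E is isomorphic to a complemented subspace of 𝓕(X).

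*Proof.* Take ε = 1/(50L) and put ηₙ = 3Σ_{j<n} ε_j. We construct an element μ₀ ∈ 𝓕(X) and, for each n, the following objects:

- finitely many atoms α of 𝒜ₙ;
- bumps ρ_α with disjoint supports, each on a subspace containing all v_σⁿ(α);
- a linear map Tₙ: Eₙ → 𝓕(X) and a map fₙ: X → Eₙ.

They will satisfy:

(a) |Σ_α |ρ_α| − 1| ≤ ηₙ.

(b) ‖μ₀ + Tₙσ − Σ_α [ρ_α, v_σⁿ(α)]‖ ≤ ηₙ for σ ∈ Σₙ.

(c) fₙ is 6L-Lipschitz, and Dfₙ = Qₙ(α) on a neighbourhood in X of supp ρ_α.

(d) Tₙ₊₁ extends Tₙ, and sup_X ‖fₙ₊₁ − fₙ‖ ≤ 2⁻ⁿ.

Start with one atom α and one bump of mass 1. Put μ₀ = [ρ_α, v₀⁰(α)], T₀ = 0 and f₀ = 0. The passage from n to n+1 has two steps.

*Step 1: splitting.* For each α choose finitely many atoms β ⊂ α of 𝒜ₙ₊₁ whose conditional probabilities λ_β sum to nearly 1. Put R_β = Qₙ₊₁(β) − Qₙ(α). By (M3), write
$$v^{n+1}_\sigma(\beta)=J_\beta\sigma+w_{\sigma,\beta}+z_{\sigma,\beta},\qquad R_\beta w_{\sigma,\beta}=0,\quad\|z_{\sigma,\beta}\|\le\varepsilon_n.$$

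Thicken ρ_α so that its subspace G strictly contains the span of all these summands and satisfies R_β(G) = R_β(X) for each chosen β. Keep the supports disjoint and inside the neighbourhoods from (c).

Choose a nonzero functional ℓ on G that vanishes on that span. Choose smooth 1-periodic functions ψ_β ≥ 0 with disjoint supports and means λ_β. Put ρ′_β = ψ_β(kℓ)ρ_α. These bumps have disjoint supports. By Lemma 2 and (M2) we can arrange, to any prescribed accuracy,
$$\sum_\beta|\rho'_\beta|\approx\sum_\alpha|\rho_\alpha|,\qquad \sum_\beta[\rho'_\beta,v^{n+1}_\sigma(\beta)]\approx\sum_\alpha[\rho_\alpha,v^n_{\pi_n\sigma}(\alpha)].\tag{1}$$
Fix the bumps ρ′_β.

*Step 2: concentration.* Fix β and let H = R_β(X) ⊂ Eₙ₊₁. If H = {0}, put ρ_β = ρ′_β and Ψ_β = 0.

Otherwise choose a lattice Λ in H whose nonzero points have norm greater than 4. Let Ψ_β: H → H be the Λ-periodization of
$$y\mapsto\min\{1,(2-\|y\|)^+\}\,y.$$
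It is bounded and 2-Lipschitz, and its derivative is the identity on Λ + int B_H. Choose a smooth Λ-periodic function ψ ≥ 0 of mean 1 supported in that open set. Put ρ_β = ψ(kR_β·)ρ′_β, where k is a new large parameter.

Choose disjoint open sets U_β ⊃ supp ρ′_β on which Dfₙ = Qₙ(α). Choose Lipschitz functions χ_β: X → [0,1], supported in U_β and equal to 1 near supp ρ′_β. These choices do not depend on k. Define
$$f_{n+1}(x)=f_n(x)+\frac1k\sum_\beta\chi_\beta(x)\Psi_\beta(kR_\beta x),$$
$$T_{n+1}e=T_n\pi_ne+\sum_\beta\big([\rho_\beta,J_\beta e]-[\rho'_\beta,J_\beta e]\big).$$

On U_β the local Lipschitz constant of fₙ₊₁ is at most L + 4L + O(1/k). Off the supports of the χ_β we have fₙ₊₁ = fₙ. Near supp ρ_β the derivative is Qₙ(α) + R_β = Qₙ₊₁(β). So (c) and (d) hold for large k.

By Lemma 2, |ρ_β| → |ρ′_β| and [ρ_β, w_{σ,β}] → [ρ′_β, w_{σ,β}]. With (1), this gives (a). In (b), the contributions of the vectors J_βσ are absorbed exactly by Tₙ₊₁. Apart from arbitrarily small terms, the only new error comes from the z_{σ,β}. It is at most
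$$\varepsilon_n\sum_\beta(|\rho_\beta|+|\rho'_\beta|)\le\tfrac52\varepsilon_n.$$
This proves (b) and completes the induction.

*Conclusion.* Subtracting (b) for σ and −σ gives ‖Tₙσ‖ ≤ 2L on Σₙ. So the maps Tₙ define a bounded operator T: E → 𝓕(X).

Put mₙ = Σ|ρ_α|. Pair (b) with fₙ, use (c) and (M1), and again subtract the relations for σ and −σ. This gives
$$\|\langle T\sigma,f_n\rangle-m_n\sigma\|\le 6L\eta_n+m_n\varepsilon\le20L\varepsilon\qquad(\sigma\in\Sigma_n).$$
By convexity and (a), ‖⟨Te,fₙ⟩ − e‖ ≤ 23Lε‖e‖ ≤ ‖e‖/2 on Eₙ.

The maps fₙ converge uniformly to a Lipschitz map f: X → E. Its linearization f̄ satisfies ‖f̄T − I_E‖ ≤ 1/2. Hence T has a bounded left inverse. ∎

## 4. Proof of Theorem A

Let E have a basis (e_j). After renorming, the basis is normalized and monotone. Let Eₙ be the span of its first n vectors, let πₙ be the basis projections, and put
$$\Sigma_n=\Big\{\sigma=\sum_{j\le n}a_je_j:\ a_j\in2^{-j}\mathbb Z,\ \|\sigma\|\le2\Big\}.$$
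Rounding each coefficient up or down shows that B_{Eₙ} ⊂ conv Σₙ. So this is a frame.

Give each finite set Σₙ an arbitrary group operation ⊕. Let Ω = ∏_{n≥1} Σₙ carry the uniform product measure and the coordinate filtration. Let X = L₁(Ω), which is isometric to L₁.

For ω ∈ Ω and σ ∈ Σₙ with partial sums σ⁽¹⁾,…,σ⁽ⁿ⁾, put
$$C^n_\sigma(\omega)=\{t\in\Omega:\ t_j=\omega_j\oplus\sigma^{(j)}\text{ for all }j\le n\}.$$
For fixed n and ω these sets are disjoint, and Cⁿ⁺¹_σ ⊂ Cⁿ_{πₙσ}. Let v_σⁿ be the L₁-normalized indicator of Cⁿ_σ, and put
$$Q_nh=\sum_{\sigma\in\Sigma_n}\Big(\int_{C^n_\sigma}h\Big)\sigma.$$

Then ‖Qₙ‖ ≤ 2 and Qₙv_σⁿ = σ, which gives (M1). Averaging over ωₙ₊₁ gives (M2). Finally (Qₙ₊₁ − Qₙ)v_σⁿ⁺¹ = σ − πₙσ. So (M3) holds without error for
$$J\Big(\sum_j a_je_j\Big)=a_{n+1}v^{n+1}_{e_{n+1}}.$$

By Proposition 3, every space with a basis is isomorphic to a complemented subspace of 𝓕(L₁). By (GK), 𝓕(L₁) has the bounded approximation property.

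The space Z = ℓ₂(𝕌) has a basis and is isomorphic to ℓ₂(Z). Each of 𝓕(L₁) and 𝕌 contains a complemented copy of Z and embeds complementably in Z. By Pełczyński's decomposition method, both are isomorphic to Z. ∎

## 5. Proof of Theorem B

The implication (2) ⇒ (1) is trivial.

### 5.1. Condition (3) in the special cases

Normalize so that ‖S‖ ≤ 1 and |rₙ| ≤ 1. For ξ ∈ X\* write ξ̂ = S\*ξ ∈ L_∞(m⊗P). If Γ ⊂ B_{X\*} is countable, symmetric and 1-norming for the separable range of S, then
$$\|\nu_n\|_{\rm var}\le\int_A\ \sup_{\xi\in\Gamma}\int_\Theta\hat\xi(s,t)r_n(t)\,dP(t)\;dm(s).\tag{2}$$

If X has the Radon–Nikodým property, S has a bounded Bochner density v. By dominated convergence,
$$\|\nu_n\|_{\rm var}=\int_A\Big\|\int_\Theta v(s,t)r_n(t)\,dP\Big\|\,dm\to0.$$
So (3) fails. In particular, (3) forces X to be infinite-dimensional.

Suppose that S: L₁ → X maps a weakly null sequence to one bounded away from 0. By uniform integrability we may truncate the sequence at a high level, pass to a subsequence and subtract its weak\* limit, which is small in L₁. This gives (3) with A a single point.

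Let X = Y\*. If Y contains ℓ₁, then X contains L₁ [9], and the preceding case applies. Otherwise choose Γ ⊂ B_Y. For almost every s, the map ξ ↦ ξ̂(s,·) extends from the rational span of Γ to a contraction from its closed span into L_∞(P). The inclusion L_∞ → L₁ is completely continuous. By Rosenthal's ℓ₁ theorem, the image of Γ is therefore relatively compact in L₁(P). Thus the integrand in (2) tends to 0, and (3) fails.

### 5.2. (1) ⇒ (3)

By (CR) there are μ_i ∈ 𝓕(K) with inf ‖μ_i‖ > 0 and ‖Σ_{i≤N} t_iμ_i‖ < 1 for all N and all signs t_i. In particular (μ_i) is weakly null.

Choose norming functions g_i in the unit ball of Lip₀(K). Along a subsequence they converge uniformly to some g. Smoothing (g_i − g)/2 by Lemma 1, and relabelling, we obtain c > 0 and f_i ∈ 𝒞 with
$$\|Df_i\|_K\le1,\qquad\|f_i\|_K\to0,\qquad\langle\mu_i,f_i\rangle\ge c.$$

Let (Θ,P) be {±1}^ℕ with its uniform measure. For each t₁,…,t_N choose a flow for Σ_{i≤N} t_iμ_i. Integrating over t gives a measure V_N on K × S_X × Θ. Let m_N be its marginal on K × Θ, and put
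$$W_Nu=\int u(x,t)\,v\;dV_N\in X\qquad(u\in C(K\times\Theta)).$$
Then ‖W_Nu‖ ≤ ∫|u| dm_N.

*The flows have an X-valued limit.* Let φ ∈ 𝒞 and let g depend only on t₁,…,tₙ. Apply the flow identity to the functions φ·x\*, x\* ∈ X\*. For N ≥ n this gives
$$W_N(\varphi\otimes g)=\sum_{i\le n}\mathbb E[gt_i]\,\langle\mu_i,\varphi\cdot{\rm id}\rangle-\int g(t)\,(D\varphi(x)v)\,x\;dV_N.$$
The sum does not depend on N. The integral lies in the compact set ‖g‖_∞‖Dφ‖_K·K.

Such products φ⊗g span a dense subspace of C(K×Θ). So along a subsequence, W_Nu → Wu in norm for every continuous u, and m_N → m̄ weak\*. The limit W extends to a contraction L₁(m̄) → X.

For f ∈ 𝒞 with Df = Σ φ_j x_j\*, put ∂f = Σ φ_j W\*x_j\* ∈ L_∞(m̄). For continuous u,
$$\int u\,\partial f\,d\bar m=\lim_N\int u(x,t)\,Df(x)v\;dV_N.$$
Hence ∂f is well defined, |∂f| ≤ ‖Df‖_K, and ∂ obeys the product rule. For g depending on finitely many signs,
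$$\int g\,\partial f\,d\bar m=\sum_j\mathbb E[gt_j]\langle\mu_j,f\rangle.\tag{3}$$

*A product measure appears.* Put h_i = t_i ∂f_i. Along a subsequence, h_i → h weak\* in L_∞(m̄). Let φ and g be as above, and let i > n. Then 𝔼[g t_i t_j] = δ_{ij}𝔼g. Applying (3) to g t_i and φf_i gives
$$\int g\varphi h_i\,d\bar m=\mathbb E[g]\,\langle\mu_i,\varphi f_i\rangle+O(\|f_i\|_K).$$
Comparing with the case g = 1, we get ∫ gφh dm̄ = 𝔼[g] ∫ φh dm̄. Thus h m̄ = λ⊗P for a signed measure λ on K. Moreover λ(K) = lim ⟨μ_i,f_i⟩ ≥ c, so h ≠ 0.

Since |h| m̄ = |λ|⊗P, the formula Su = W(hu) defines a contraction L₁(|λ|⊗P) → X. Put ν_i(B) = S(1_B ⊗ t_i). Then
$$\|\nu_i\|_{\rm var}\ge\int_K\langle Df_i,d\nu_i\rangle=\int hh_i\,d\bar m\longrightarrow\int h^2\,d\bar m>0.$$
Normalizing |λ| gives condition (3) of the theorem.

### 5.3. (3) ⇒ (2)

*A set on which the oscillation persists.* Use the normalization and the set Γ from 5.1. Apply the reverse Fatou lemma to inequality (2). We obtain δ ∈ (0,1), a set A₀ of positive measure, and measurable choices n_k(s) ↑ ∞ and γ_k(s) ∈ Γ for s ∈ A₀, such that
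$$\int a_kb_k\,dP>8\delta,\qquad\text{where }a_k=\widehat{\gamma_k(s)}(s,\cdot),\quad b_k=r_{n_k(s)}.$$

The unit ball of L_∞(P) is weak\* compact and metrizable. By the Kuratowski–Ryll-Nardzewski selection theorem, choose measurably in s a cluster point of the sequence of pairs (a_k, a_kb_k). After removing a null set from A₀, its second component has a jointly measurable version h(s,t). Since h ≤ 1 and ∫h(s,·) dP ≥ 8δ, the set B_s = {t : h(s,t) ≥ 4δ} has measure at least 4δ.

**Claim.** Fix s ∈ A₀ and η > 0. Take finitely many u ∈ L₁(P), and finitely many g ≥ 0 in L₁(P) that vanish off B_s and have ∫g ≥ 1/2. Then there are r ∈ {rₙ} and ℓ ∈ Γ − Γ such that, for all these u and g,
$$\Big|\int ur\Big|\le\eta,\qquad\Big|\int\hat\ell(s,\cdot)g\Big|\le\eta,\qquad\int\hat\ell(s,\cdot)gr\ge\delta.$$

To see this, work along a subsequence converging to the cluster point. Take ℓ = γ_k(s) − γ_j(s) and r = b_k, with j large and then k much larger. The first inequality holds because (b_k) is weak\* null, and the second because (a_k) converges weak\*. The third holds because ∫a_kb_kg → ∫hg ≥ 2δ, while ∫a_jb_kg → 0 for fixed j.

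*A martingale of cubes.* Fix 0 < κ ≤ 1/4. We build a countably branching tree with transition probabilities. A node at level n carries:

- a set F ⊂ A₀ of positive measure;
- functionals ξ₁,…,ξₙ of norm at most 2/δ;
- bounded measurable functions g_σ ≥ 0 on F × Θ, for σ ∈ {±1}ⁿ, that vanish when t ∉ B_s.

We require, for s ∈ F and i ≤ n,
$$\Big|\int g_\sigma\,dP-1\Big|\le\tfrac12-2^{-n-1},\qquad\Big|\int\hat\xi_ig_\sigma\,dP-\sigma_i\Big|\le\kappa(2^{-i}-2^{-n-1}).\tag{4}$$
At the root take F = A₀ and g(s,·) = 1_{B_s}/P(B_s).

Given a node, apply the Claim at each s ∈ F with η = κδ2⁻ⁿ⁻². Use the functions g_σ(s,·) as the g's, and both g_σ(s,·) and (ξ̂_i g_σ)(s,·) as the u's. Partition F according to the first successful pair (r,ℓ) in a fixed enumeration, and discard null pieces.

Each piece F′ and each sign ω = ±1 give a child, of conditional probability m(F′)/(2m(F)). It carries the set F′, the old functionals, and
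$$\xi_{n+1}=\omega\ell/\delta,\qquad g_{(\sigma,\tau)}=g_\sigma\,(1+\omega\tau\theta_\sigma r)\quad(\tau=\pm1),$$
where θ_σ(s) = δ / ∫ℓ̂ g_σ r dP ∈ (0,1]. The old integrals in (4) change by at most η. The new integral ∫ξ̂ₙ₊₁ g_{(σ,τ)} dP differs from τ by at most η/δ. So (4) persists.

The branches of the tree form a filtered probability space. At a node of level n put v_σⁿ = S(1_F g_σ)/m(F). Then
$$\|v^n_\sigma\|\le\tfrac32,\qquad|\xi_i(v^n_\sigma)-\sigma_i|\le\kappa2^{-i},\qquad\mathbb E[v^{n+1}_{(\sigma,\tau)}\mid\mathcal A_n]=v^n_\sigma.\tag{5}$$

*The frame.* With the convention e₀ = 0, let
$$E_n=\{e=(e_j)_{j\ge1}\in\ell_\infty:\ e_j=e_{\lfloor j/2\rfloor}\text{ for all }j>n\}.$$
The closure E of their union is the space of continuous functions on the binary tree compactified by its ends. By Milutin's theorem, E is isomorphic to C[0,1].

The first n coordinates identify Eₙ isometrically with ℓ_∞ⁿ. Under this identification let πₙ retain the first n coordinates, let Σₙ = {±1}ⁿ, and let Qₙ = (ξ₁,…,ξₙ). By (5), conditions (M1) and (M2) hold with L = 2/δ whenever κ ≤ ε.

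For (M3), put p = ⌊(n+1)/2⌋ and ζ = ξₙ₊₁ − ξ_p, with ξ₀ = 0. Then ker(Qₙ₊₁ − Qₙ) = ker ζ, and
$$|\zeta(v^{n+1}_\sigma)-(\sigma_{n+1}-\sigma_p)|\le2\kappa2^{-p}\le\tfrac12.$$
Some σ has σₙ₊₁ − σ_p ≥ 1. So there is u ∈ X with ζ(u) = 1 and ‖u‖ ≤ 3. The map Je = (eₙ₊₁ − e_p)u vanishes on Eₙ and satisfies (M3) with εₙ = 6κ2⁻ᵖ. These numbers sum to 18κ. Since κ is arbitrarily small, Proposition 3 applies. ∎

## 6. A control measure

Let (μₙ) be weakly Cauchy in 𝓕(K), with ‖μₙ‖ < 1. Choose flows for the μₙ, and let mₙ be their marginals on K. After passing to a subsequence, mₙ → m weak\*. We call m a *control measure* for that subsequence. Its mass is at most 1.

Below, (t_j) are independent uniform signs.

**Lemma 4.** Let m be a control measure for (μₙ). Suppose that g_j ∈ 𝒞 satisfy sup_j ‖Dg_j‖_K < ∞, ‖g_j‖_K → 0 and
$$C:=\sup_N\ \mathbb E\int_K\Big\|\sum_{j\le N}t_jDg_j\Big\|\,dm<\infty.\tag{6}$$
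Then supₙ |⟨μₙ,g_j⟩| → 0 as j → ∞.

*Proof.* Assume ‖Dg_j‖_K ≤ 1. By Jensen's inequality, the bound C holds for every subsequence of (g_j). For fixed n we have ⟨μₙ,g_j⟩ → 0. So if the lemma fails, we may assume that |⟨μ_{n_j},g_j⟩| ≥ c > 0 with n_j → ∞. Fix R > 4C/c.

We select a further subsequence inductively, relabelling as we go. Given g₁,…,g_{j−1}, put
$$s_j(x,t)=\max_{0\le k<j}\Big\|\sum_{i\le k}t_iDg_i(x)\Big\|.$$
For each t₁,…,t_{j−1} choose χ_j ∈ 𝒞 with values in [0,1], equal to 1 on K ∩ {s_j ≤ R} and to 0 on K ∩ {s_j ≥ R+1}. Multiplying by χ_{j−1}, we may assume χ_j ≤ χ_{j−1}.

By Doob's inequality, 𝔼 m{s_j ≥ R} ≤ C/R < c/4. The finitely many sets {s_j ≥ R} are closed, and mₙ → m. So we can take the next pair (g_j,n_j) far enough out that, for all choices of signs,
$$(1+\|D\chi_j\|_K)\|g_j\|_K\le2^{-j},\qquad\text{and also}\qquad\mathbb E\,m_{n_j}\{s_j\ge R\}\le c/2.\tag{7}$$

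The series H_t = Σ t_jχ_jg_j converges uniformly on K. If χ_j(x) > 0, then ‖Σ_{i≤j} t_iDg_i(x)‖ ≤ R+2. Since χ_j decreases in j, Abel summation gives ‖Σ_{j≤N} t_jχ_jDg_j‖_K ≤ R+2. With (7), this shows that H_t and its partial sums are (R+3)-Lipschitz on K.

The functions Φₙ(t) = ⟨μₙ,H_t⟩ are uniformly bounded. They converge pointwise because (μₙ) is weakly Cauchy, and hence they converge in L₂. Therefore supₙ |𝔼 t_jΦₙ| → 0 as j → ∞.

On the other hand, χ_j depends only on t₁,…,t_{j−1}, so 𝔼 t_jΦₙ = 𝔼⟨μₙ,χ_jg_j⟩. The flow identity and (7) give
$$\mathbb E\,|\langle\mu_{n_j},(1-\chi_j)g_j\rangle|\le c/2+2^{-j}.$$
Thus |𝔼 t_jΦ_{n_j}| ≥ c/2 − 2⁻ʲ, a contradiction. ∎

## 7. Proof of Theorem C

### Weak sequential completeness

By (CR) it suffices to treat 𝓕(K). In the reflexive case, replace X by the closed span of K. So in both cases X = Y\* is separable and Y has property (u).

Let (μₙ) be weakly Cauchy in 𝓕(K). After scaling and passing to a subsequence, it has a control measure m. The space H = L₂(m;Y) has the separable dual L₂(m;X). It also has property (u), since L₂(m;Y) has (u) whenever Y does [12]. (When Y is reflexive, so is H. When Y has an unconditional basis, H is isomorphic to an order continuous lattice and [14, II, 1.c.2] suffices.)

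Write q(f) = supₙ |⟨μₙ,f⟩|.

**Claim.** If g_k ∈ 𝒞_Y, ‖Dg_k‖_K ≤ 1 and g_k → f uniformly on K, then some successive convex combinations g′_k satisfy q(g′_k − f) → 0.

Pass to a subsequence for which (Dg_k) is weakly Cauchy in H. By (u), Dg_k − z_k is weakly null, where the z_k are the partial sums of a wuC series Σy_i. Mazur's theorem gives successive convex combinations g′_k and z′_k, with the same coefficients, such that ‖Dg′_k − z′_k‖_H ≤ 2⁻ᵏ.

Let k₁ < l₁ < k₂ < l₂ < ⋯. Every finite sum Σ ±(z′_{l_j} − z′_{k_j}) is a combination of the y_i with coefficients in [−1,1]. These sums are therefore bounded in H. So the functions g′_{l_j} − g′_{k_j} satisfy (6), and Lemma 4 gives q(g′_{l_j} − g′_{k_j}) → 0. Hence (g′_k) is q-Cauchy. Since ⟨μₙ,g′_k⟩ → ⟨μₙ,f⟩ for each n, the Claim follows.

Put Λ(f) = limₙ ⟨μₙ,f⟩, so that |Λ| ≤ q. Suppose that Λ ∉ 𝓕(K). Then Λ is not weak\* continuous on the unit ball of Lip₀(K), where the weak\* topology is that of uniform convergence. So there are 1-Lipschitz functions f_j with ‖f_j‖_K → 0 and Λ(f_j) > c > 0.

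By Lemma 1(a) and the Claim, applied to each f_j, there are g_j ∈ 𝒞_Y with ‖Dg_j‖_K ≤ 1, ‖g_j‖_K → 0 and Λ(g_j) > c. Applying the Claim once more, to (g_j) with f = 0, gives a contradiction. Thus (μₙ) converges weakly.

If X has an unconditional basis and omits c₀, the basis is boundedly complete. So X is isomorphic to the dual of a space with an unconditional basis, and the result applies. The converse follows from (GK).

### The Dunford–Pettis property of 𝓕(ℓ₁)

For X = ℓ_p or c₀, let P_k be the basis projections and put
$$M_kf(x)=\int f(P_kx+y)\,\vartheta_k(y)\,dy.$$
Here ϑ_k is a smooth probability density supported in the ball of radius 1/k in P_kX. The maps M_k are linear and do not increase Lipschitz constants. For real Lipschitz f we have M_kf ∈ 𝒞, and M_kf → f uniformly on K.

Suppose that 𝓕(ℓ₁) fails the Dunford–Pettis property. By (CR) there are a weakly null sequence (μₙ) in some 𝓕(K), with control measure m, and a weakly null sequence (fₙ) in the unit ball of Lip₀(ℓ₁), such that ⟨μₙ,fₙ⟩ > c > 0. Note that ‖fₙ‖_K → 0.

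Fix a free ultrafilter on ℕ. Let A_if be the weak\* limit in L_∞(m) of the partial derivatives ∂_iM_kf as k runs along it. Each A_i is a bounded linear operator. The inclusion L_∞(m) → L₂(m) is completely continuous, so ‖A_ifₙ‖₂ → 0 as n → ∞.

Put N₀ = 0. Given N_{j−1}, choose n_j ≥ j with Σ_{i≤N_{j−1}} ‖A_if_{n_j}‖₂ < 2⁻ʲ. By Mazur's theorem, some convex combination g_j of the functions M_kf_{n_j}, with large k, satisfies
$$\|g_j-f_{n_j}\|_K<2^{-j},\qquad\langle\mu_{n_j},g_j\rangle>c,\qquad\sum_{i\le N_{j-1}}\|\partial_ig_j\|_2<2^{-j}.$$
Choose N_j > N_{j−1} so that g_j depends only on the first N_j coordinates.

Up to errors summable in L₁(m;ℓ_∞), the derivatives Dg_j occupy disjoint blocks of coordinates and have norm at most 1. So (6) holds with C ≤ 2. This contradicts Lemma 4. ∎

## 8. Proof of Theorem D

**Proposition 5.** Let 1 < r < ∞. Then ℓ_r is not isomorphic to a complemented subspace of 𝓕(ℓ_p) when r < p < ∞, nor of 𝓕(c₀) when r < 2.

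*Proof.* Suppose otherwise, and let X be the underlying space. Use (CR), rescale, and pass to a subsequence of the coordinates of ℓ_r. We obtain a 1-Lipschitz map f = (f_i): X → ℓ_r and a weakly null sequence (μ_i) in 𝓕(K), with control measure m, such that ⟨μ_i,f_i⟩ > c > 0. Since f(K) is compact, ‖f_i‖_K → 0.

After discarding finitely many i, there is a > 0 with the following property. For every i, if gᵏ ∈ 𝒞, ‖Dgᵏ‖_K ≤ 1 and gᵏ → f_i uniformly on K, then
$$\liminf_k\int\|Dg^k\|\,dm\ge a.\tag{8}$$
Indeed, otherwise there would be i_j → ∞ and g_j ∈ 𝒞 with ‖Dg_j‖_K ≤ 1, ‖g_j‖_K → 0, ⟨μ_{i_j},g_j⟩ > c and ∫‖Dg_j‖ dm ≤ 2⁻ʲ. That contradicts Lemma 4.

Let r′ and p′ be the conjugate exponents. Since f is 1-Lipschitz, every finitely supported sequence b satisfies
$$\Big\|\sum_ib_i\,DM_kf_i(x)\Big\|_{X^*}\le\|b\|_{r'}.\tag{9}$$

If X = c₀, then X\* = ℓ₁ has cotype 2. So (9) gives
$$\sum_{i\le n}\|DM_kf_i(x)\|\le C_0\,n^{1/2+1/r'}$$
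with an absolute constant C₀. By (8), an ≤ C₀n^{1/2+1/r′} for all n. This is impossible because r′ > 2.

If X = ℓ_p, the space L₂(m;ℓ_{p′}) is reflexive. A diagonal argument and Mazur's theorem give successive convex combinations M′_k of the operators M_k such that, for every i, DM′_kf_i converges in norm to some ω_i. By (8), ∫‖ω_i‖ dm ≥ a.

By (9), for almost every x the assignment e_i ↦ ω_i(x) defines a contraction ℓ_{r′} → ℓ_{p′}. It is compact by Pitt's theorem, since r′ > p′. So ‖ω_i(x)‖ → 0 almost everywhere, and dominated convergence gives a contradiction. ∎

By (GK), ℓ_r embeds complementably in 𝓕(ℓ_r). So Proposition 5 separates the spaces 𝓕(ℓ_p), 1 < p < ∞, from one another. They all fail the Dunford–Pettis property, which separates them from 𝓕(ℓ₁) by Theorem C.

By Theorem B, no 𝓕(ℓ_p) with 1 ≤ p < ∞ contains c₀, while 𝓕(c₀) and 𝓕(L₁) both do. Finally, ℓ_{3/2} embeds complementably in 𝓕(L₁) by Theorem A, but not in 𝓕(c₀) by Proposition 5. This proves Theorem D. ∎
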